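\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{definition}{\bf Definition}[section]
\newtheorem{prop}[definition]{\bf Proposition}
\newtheorem{rem}[definition]{\bf Remark}
\newtheorem{lemma}[definition]{\bf Lemma}
\newtheorem{theorem}[definition]{\bf Theorem}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\cc}{\mathbf c}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\DeclareMathOperator{\curl}{curl}

\title[A cascade of boundary layers down to Kato's scale]{A cascade of boundary layers down to Kato's scale for the 2D Navier-Stokes equations in a bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This work is concerned with the size of the vorticity created by a no-slip wall in a planar flow of small viscosity $\nu$. Prandtl's theory predicts the order $\nu^{-1/2}$, while a bounded velocity leaves room for the order $\nu^{-1}$, which corresponds to Kato's layer. We prove that the second exponent is attained. In every smooth bounded domain, possibly multiply connected, forces tending to zero in $\mathcal C^\infty$ and acting on a fluid initially at rest produce a wall vorticity and an enstrophy of size at least $\nu^{-1+o(1)}$, and a palinstrophy of size at least $\nu^{-3+o(1)}$, while the velocity tends to zero. The same growth occurs along a sequence of viscosities for a generic smooth force, flat at the initial time and independent of $\nu$. It can also be triggered in any Prandtl layer with a Rayleigh-unstable profile by a force of size $\nu^N$, with $N$ arbitrary. The proof constructs arbitrarily many nested layers, of thicknesses close to $\nu^{1/2},\nu^{3/4},\nu^{7/8},\ldots$, each one generated by an instability of the previous one.
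\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
When a viscous fluid fills the whole plane, its vorticity obeys a maximum principle and, for smooth data, remains bounded uniformly in the viscosity $\nu$. A no-slip wall destroys this structure. As observed by Quartapelle and Valz-Gris \cite{QV}, the vorticity then satisfies no local boundary condition, but is orthogonal to harmonic functions. Lequeurre and Munnier \cite{LM} built on this fact a complete theory of the vorticity equation in bounded domains. They obtained global bounds for the enstrophy $\|\omega\|_{L^2}^2$ and the palinstrophy $\|\nabla\omega\|_{L^2}^2$, with constants involving $\exp(\cc\,\nu^{-4})$; see \cite[Section 8]{LM}. Such bounds leave open the question of how much vorticity a wall really produces as $\nu\to0$.

Two scales compete for the answer. In Prandtl's theory, the vorticity is concentrated in a layer of thickness $\nu^{1/2}$, and its maximum and the enstrophy are both of order $\nu^{-1/2}$. This description has been justified under analyticity or Gevrey assumptions, by Sammartino and Caflisch \cite{SC}, Maekawa \cite{Mae} and G\'erard-Varet, Maekawa and Masmoudi \cite{GMM} among others. On the other hand, Kato \cite{Kato} showed that convergence to a smooth Euler flow is decided in a layer of thickness $\nu$, the critical size of the enstrophy being $\nu^{-1}$. Numerical simulations of vortices hitting a wall have been read in favor of either scale. We refer to Nguyen van yen {\it et al.} \cite{NWKFS}, who connect an enstrophy of order $\nu^{-1}$ with the Rayleigh instability of the boundary layer, to the survey \cite{CvH}, and to \cite{CB} for a recent discussion.

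To our knowledge, rigorous results for smooth data go one step beyond Prandtl's scale. Grenier \cite{Gre} proved that an unstable shear layer develops waves, which create a sublayer of thickness $\nu^{3/4}$. Grenier and Nguyen studied this sublayer in \cite{GN1}. In \cite{GN2}, allowing a very small force, they followed the waves until their amplitude is of order one. The picture of a hierarchy of ever thinner sublayers, ending at Kato's scale, is suggested by these works and is not ours. We know of no construction going past the thickness $\nu^{3/4}$.

The aim of this paper is to construct the hierarchy to an arbitrary depth, in any smooth bounded domain. It follows that no bound of the form $\nu^{-1+\varepsilon}$, with $\varepsilon>0$, holds for the vorticity or for the peak enstrophy, even for a fluid starting from rest under one fixed $\mathcal C^\infty$ force. For the maximum of the vorticity, the exponent $1$ is optimal among bounded flows. We borrow the high order approximation of an unstable wave from \cite{Gre}, and the use of conormal derivatives from Masmoudi and Rousset \cite{MR}. Letting each scale amplify the next one, from seeds planted by a force, is in the spirit of the work of C\'ordoba and Mart\'{\i}nez-Zoroa \cite{CMZ} on the Euler equations. The force is essential in our argument, and the growth obtained is short-lived. In particular, we do not decide whether the inviscid limit holds in the energy norm.

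\section{General settings}
The fluid occupies a bounded connected open set $\F\subset\mathbb R^2$, whose boundary $\Sigma$ consists of finitely many disjoint $\mathcal C^\infty$ Jordan curves. We write $(v_1,v_2)^\perp=(-v_2,v_1)$ and $\omega=\curl u=\nabla^\perp\cdot u$. With $P$ the Bernoulli pressure, the Navier-Stokes (NS) equations read:
\begin{equation}\label{NS}
\mathsf N(u)+\nabla P=f\quad\text{and}\quad\nabla\cdot u=0\quad\text{in }\F,\qquad u=0\quad\text{on }\Sigma,
\end{equation}
where
$$\mathsf N(u)=\partial_tu+\mathsf B(u,u)-\nu\nabla^\perp\curl u\qquad\text{and}\qquad\mathsf B(u,v)=(\curl u)\,v^\perp.$$
We recall that Leray solutions to \eqref{NS} are global and unique, and that $u(t)\in L^2(\F)$ depends continuously on $f\in L^2(0,1;L^2(\F))$; see \cite[Chap.~III]{Tem}.

\subsection{The NS system near the boundary}
Each component of $\Sigma$ has a neighborhood in $\overline\F$, called a {\it collar}, with smooth orientation preserving conformal coordinates $(x,y)$, where $x$ is periodic, $0\leqslant y\leqslant y_0$ and the wall is $\{y=0\}$. Indeed, take for $y$ the harmonic function equal to $0$ on this component and to $1$ on a nearby parallel curve, and for $x$ a conjugate function. Hopf's lemma shows that these are coordinates near the wall. The metric is $\rho\,({\rm d}x^2+{\rm d}y^2)$, with $\rho$ smooth and positive. We fix a point $O\in\Sigma$ and normalize the coordinates so that $O=(0,0)$ and $\rho(O)=1$.

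In the collars, vector fields are represented by their covariant components $(v_1,v_2)$. Then $\nabla$, $\nabla^\perp$ and $v^\perp$ keep their Cartesian expressions, the incompressibility condition is $\partial_xv_1+\partial_yv_2=0$, and
$$\curl v=\rho^{-1}(\partial_xv_2-\partial_yv_1).$$
Outside the collars, $(x,y)$ stand for Cartesian coordinates.

We set $\partial^\alpha=\partial_t^{\alpha_0}\partial_x^{\alpha_1}\partial_y^{\alpha_2}$ and $\la s\ra=1+|s|$. We fix a smooth function $\zeta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Positive constants independent of $\nu$ are denoted by $\cc$, and $\nu$ is always assumed small. The notation $A\lesssim B$ means that, {\it for every $s>0$}, one has $A\leqslant\cc_s\nu^{-s}B$. Logarithmic factors are therefore harmless.

\subsection{Main results}
\begin{definition}
Let $\varepsilon>0$. A vorticity field $\omega$ is said to be $\varepsilon$-extremal, at viscosity $\nu$, if $|\omega|\geqslant\nu^{-1+\varepsilon}$ on a subset of $\Sigma$ of length at least $\nu^\varepsilon$, and
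\begin{equation}\label{extremal}
\|\omega\|_{L^p(\F)}\geqslant\nu^{-1+\frac1p+\varepsilon}\quad\text{for all }p\in[1,\infty],\qquad\|\nabla\omega\|^2_{L^2(\F)}\geqslant\nu^{-3+\varepsilon}.
\end{equation}
\end{definition}
Up to $\varepsilon$, these are the sizes found in a layer of thickness $\nu$ across which the velocity varies by one unit. Denote by $\mathfrak X$ the Fr\'echet space of the $\mathcal C^\infty$ forces on $[0,1]\times\overline\F$ that vanish to infinite order at $t=0$.

\begin{theorem}\label{THEO:rest}
There exist forces $f_\nu\to0$ in $\mathfrak X$, times $t_\nu\to0$ and numbers $\varepsilon_\nu\to0$, as $\nu\to0$, with the following property. The solution $u_\nu$ to \eqref{NS} with force $f_\nu$ and $u_\nu(0)=0$ satisfies $\sup_{[0,t_\nu]\times\F}|u_\nu|\to0$, and $\omega_\nu(t_\nu)$ is $\varepsilon_\nu$-extremal.
\end{theorem}

\begin{theorem}\label{THEO:generic}
For every $f$ in a dense $G_\delta$ subset of $\mathfrak X$, there exist $\nu_m\to0$ and $t_m\to0$ such that the vorticity $\omega_m$ of the solution starting from rest, with force $f$ and viscosity $\nu_m$, satisfies:
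\begin{equation}\label{generic}
\|\omega_m(t_m)\|_{L^\infty}>\nu_m^{-1+\frac1m},\quad\|\omega_m(t_m)\|^2_{L^2}>\nu_m^{-1+\frac1m},\quad\|\nabla\omega_m(t_m)\|^2_{L^2}>\nu_m^{-3+\frac1m}.
\end{equation}
\end{theorem}

The same growth can be triggered in a flow of order one. To state this, we need:
\begin{definition}
A profile is a real function $U\in\mathcal C^\infty([0,\infty))$ such that $U(0)=0$ and all the derivatives of $U$ decrease rapidly. A mode of $U$ is a triple $(\xi,\lambda,\varphi)$, where $\xi>0$, $\Re\lambda>0$, and $\varphi$ decreases rapidly with all its derivatives and solves Rayleigh's equation:
$$(\lambda+i\xi U)(\varphi''-\xi^2\varphi)=i\xi U''\varphi,\qquad\varphi(0)=0,\quad\varphi'(0)=-1.$$
A profile that admits a mode is called unstable.
\end{definition}

\begin{theorem}\label{THEO:prandtl}
Let $u_\nu$ be smooth solutions to \eqref{NS} on $[0,t_\ast]$, with forces $f_\nu$. Assume that $|\partial^\alpha u_\nu|\leqslant\cc_\alpha$ outside the collars and that, in the collars:
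\begin{equation}\label{hyp_prandtl}
\begin{aligned}
|\partial^\alpha u_\nu|&\leqslant\cc_\alpha(y+\sqrt\nu)^{-\alpha_2},\\
\big|\partial_y^q\big[u_{\nu,1}(t_\ast,0,y)-U(y/\sqrt\nu)\big]\big|&\leqslant\cc_q(y+\sqrt\nu)^{1-q},
\end{aligned}
\end{equation}
for all $\alpha$ and $q$, where the second bound is taken above the point $O$ and $U$ is an unstable profile. Then, for every $\varepsilon>0$, every integer $N$ and $\nu$ small, there exists a smooth force $g_\nu$ with $\|g_\nu\|_{\mathcal C^N([0,t_\ast]\times\overline\F)}\leqslant\nu^N$ and the following property. The solution $\tilde u_\nu$ with force $f_\nu+g_\nu$ and initial value $u_\nu(0)$ satisfies $\sup|\tilde u_\nu-u_\nu|\to0$, and its vorticity at time $t_\ast$ is $\varepsilon$-extremal.
\end{theorem}

\begin{rem}
\begin{enumerate}
\item A truncated Prandtl expansion with smooth, rapidly decreasing correctors satisfies \eqref{hyp_prandtl}, $U$ being its leading velocity profile at $(t_\ast,O)$.
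\item In Theorem~\ref{THEO:rest}, the exponent $1$ for the maximum of the vorticity is optimal; see Proposition~\ref{PROP:upper}. By the energy inequality, $\nu^{-1}$ is also the highest order that the enstrophy can keep during a time independent of $\nu$.
\end{enumerate}
\end{rem}

\subsection{Guiding ideas}
Consider a layer $aU(y/\delta)$ with $U$ unstable. It amplifies waves of length $\delta$ on the time scale $\tau=\delta/a$. These waves slip along the wall and create a Stokes layer of thickness $\sqrt{\nu\tau}$. If $a$ is close to $1$ on a logarithmic scale, the thickness is thus transformed according to $\delta\mapsto\sqrt{\nu\delta}$, whose fixed point is Kato's scale. Three difficulties arise when one iterates this process.

First, the Stokes layer of a given wave has no reason to be unstable. We shall superpose finitely many modes, whose Stokes layers can approximate any profile.

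Second, from the second step on, the flow is not parallel and may be more unstable elsewhere than where we wish to perturb it. The errors can then grow faster than the wave. We shall prescribe their unstable components at the final time, as in the Lyapunov-Perron method. No bound on the linearized evolution around the actual flow is needed.

Third, a localized wave generates a mean flow, which is not localized and creates Stokes layers on the whole of $\Sigma$. It varies slowly along the wall, so that it is governed at leading order by the Leray projector and the heat equation.

At each step we give up a small power of $\nu$ in amplitude. This makes the step weakly nonlinear, and finitely many corrections then reduce the error below any power of $\nu$.

\subsection{Organization of the paper}
Unstable profiles are studied in Section~\ref{SEC:profiles}. In Section~\ref{SEC:linear} we build an approximate inverse of the NS equations linearized around a layer. It is used in Section~\ref{SEC:sublayer} to create one sublayer. The theorems are proved in Section~\ref{SEC:cascade}, and Section~\ref{SEC:conclude} contains some concluding remarks. Three linear problems are solved in Appendix~\ref{APP}.

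\section{Unstable profiles}\label{SEC:profiles}
Let $U$ be a bounded real function on $(0,\infty)$ such that $U-U_\infty\in L^1$ for some constant $U_\infty$. For $\Re\xi>0$ and $\Im c>0$, consider the system:
\begin{equation}\label{jost}
F'=(U-c)^{-2}G,\qquad G'=\xi^2(U-c)^2F.
\end{equation}
Its matrix is $M_\infty+M(y)$, where $M_\infty$ is constant with eigenvalues $\pm\xi$ and $M\in L^1$. Up to a factor, its only decaying solution is $(F,G)=e^{-\xi y}Z(y)$, where $Z$ solves the Volterra equation:
$$Z(y)=\big(1,-\xi(U_\infty-c)^2\big)-\int_y^\infty e^{(M_\infty+\xi)(y-s)}M(s)Z(s)\dd s.$$
The exponential in this integral is bounded. Hence $D_U(\xi,c)=F(0)$ is holomorphic in $(\xi,c)$. Moreover, $D_{U_n}\to D_U$ locally uniformly provided that
\begin{equation}\label{conv_U}
\sup_n\|U_n\|_{L^\infty}<\infty,\quad U_{n,\infty}\to U_\infty,\quad U_n-U_{n,\infty}\to U-U_\infty\text{ in }L^1.
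\end{equation}
If $U$ is a profile and $\xi>0$, the substitution $\varphi=(U-c)F$, $\lambda=-i\xi c$ turns \eqref{jost} into Rayleigh's equation. A nonzero solution vanishing at $0$ has $\varphi'(0)\neq0$, so the modes correspond exactly to the zeros of $D_U$. At such a zero, $\int(U-c)^2(|F'|^2+\xi^2|F|^2)=0$. Separating real and imaginary parts, as Howard \cite{How} does, we get:
\begin{equation}\label{howard}
\Im c\leqslant\sup U-\inf U.
\end{equation}
In particular $D_U(\xi,\cdot)$ does not vanish identically. By Hurwitz's theorem, its zeros persist under small changes of $\xi$, and under small changes of $U$ in the sense of \eqref{conv_U}.

\begin{lemma}\label{LEM:many}
If $U$ is an unstable profile, the set of the numbers $\lambda$ occurring in modes with $\xi$ rational has an accumulation point in $\{\Re\lambda>0\}$.
\end{lemma}
\begin{proof}
Let $D_U(\xi_0,c_0)=0$ and $\lambda_0=-i\xi_0c_0$. There are distinct rationals $\xi_n\to\xi_0$ and numbers $c_n\to c_0$ with $D_U(\xi_n,c_n)=0$. If $-i\xi_nc_n=\lambda_0$ for infinitely many $n$, the real analytic function $\xi\mapsto D_U(\xi,i\lambda_0/\xi)$ vanishes on $(0,\infty)$. This contradicts \eqref{howard} as $\xi\to0$. So $\lambda_0$ is an accumulation point.
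\end{proof}

\begin{lemma}\label{LEM:reproduce}
Let $\Lambda\subset\{\Re\lambda>0\}$ have an accumulation point in this half-plane. There exist finitely many $\lambda_j\in\Lambda$ and $\gamma_j\in\mathbb C$ such that
\begin{equation}\label{def_Uplus}
U^+(Y)=\Re\sum_j\gamma_j\big(1-e^{-\sqrt{\lambda_j}\,Y}\big)
\end{equation}
is an unstable profile and $(U^+)'(0)\neq0$. The square root is the principal one.
\end{lemma}
\begin{proof}
The functions $e^{-\sqrt\lambda\,Y}$, $\lambda\in\Lambda$, span a dense subspace of $L^1(\la Y\ra{\rm d}Y)$. Indeed, an element of the dual space that annihilates them has a Laplace transform with accumulating zeros in the right half-plane, and hence is zero. We can therefore choose profiles $U_n$ of the form \eqref{def_Uplus} such that $U_n'$ is within $1/n$, in this space, of a nonnegative function of integral $1$ supported in $[1,1+1/n]$. They converge in the sense of \eqref{conv_U} to the indicator function $H$ of $(1,\infty)$. Solving \eqref{jost} on both sides of $Y=1$ gives:
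$$D_H(\xi,c)=e^{-\xi}\big(\cosh\xi+c^{-2}(1-c)^2\sinh\xi\big).$$
For $\xi>0$, this vanishes at $c=(1-i\sqrt{\coth\xi})^{-1}$, whose imaginary part is positive. So $U_n$ is unstable for $n$ large. A small change of one coefficient $\gamma_j$ preserves instability and makes $U_n'(0)$ nonzero.
\end{proof}

\section{The linearized problem near a layer}\label{SEC:linear}
\subsection{Function spaces}
From now on $h=\nu^\kappa$, where $\kappa>0$ is fixed. In this section lengths are measured in units of a number $\delta$. The domain is $\delta^{-1}\F$, the collars have height $y_0/\delta$, the letter $\rho$ stands for $\rho(\delta x,\delta y)$, and $\rho_0(x)$ is its value on the wall. The time ranges over $(-\infty,0]$ and the viscosity is denoted by $\theta^2$. We are also given a length $\ell$ and a closed set $W$ of abscissas in the collar of $O$. We assume that:
\begin{equation}\label{parameters}
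\delta\geqslant\nu,\qquad\nu\leqslant\theta\leqslant h,\qquad h^{-1}\leqslant\ell\leqslant h/\delta,\qquad W\subset\{|x|\leqslant\cc h/\delta\}.
\end{equation}
Set $r=\min\{y+\theta,\ell\}$ in the collars and $r=\ell$ elsewhere. All the functions below are smooth, depend on $\nu$, and may be complex valued.

\begin{definition}
Let $m$ be a positive weight.
\begin{enumerate}
\item $S^\circ(m)$ consists of the functions $g$ such that $|\partial^\alpha g|\lesssim m\,\ell^{-\alpha_1}r^{-\alpha_2}$ for all $\alpha$.
\item $S(m)$ is the union of the spaces $S^\circ(me^{\sigma t})$ over $\sigma>0$ independent of $\nu$.
\item $S_W(m)$ consists of the functions supported in $\{x\in W,\ y\leqslant2\ell\}$ that belong, for some such $\sigma$ and every $M$, to $S^\circ(me^{\sigma t}\la y\ra^{-M})$.
\end{enumerate}
\end{definition}
Weights multiply under products, while $\partial_x$ and $\partial_y$ divide the weight by $\ell$ and $r$ respectively. In $S(m)$ and $S_W(m)$, a factor $\la t\ra$ is absorbed by lowering $\sigma$. In $S_W(m)$, a factor $\la y\ra$, and hence a factor $r$, is absorbed as well.

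\begin{definition}
A slow field is a divergence-free field, tangent to the wall, with components in $S(1)$. A wave is a field $\nabla^\perp(e^{i\xi x}\varphi)$, where $\xi\in\mathbb R\setminus\{0\}$ is independent of $\nu$ and $\varphi\in S_W(r)$ vanishes on the wall. The space $\mathbf V$ consists of the finite sums of slow fields and waves. The space $\mathbf R$ consists of the finite sums
$$F=F^0+\sum_{\xi\neq0}e^{i\xi x}F^\xi,\qquad F^0\in S(1)\times S(\ell/r),\quad F^\xi\in S_W(1)\times S_W(1/r),$$
with frequencies independent of $\nu$. We write $F\equiv F'$ when $F-F'$ is the sum of an element of $h\mathbf R$ and of the gradient of a smooth function.
\end{definition}

\begin{lemma}\label{LEM:bilinear}
The map $\mathsf B$ sends $\mathbf V\times\mathbf V$ into $\mathbf R$, and pairs of slow fields into $\ell^{-1}\mathbf R$.
\end{lemma}
\begin{proof}
For a slow field, $v_2=-\int_0^y\partial_xv_1$ in the collars. Hence $v_2\in S(r/\ell)$ and $\curl v\in S(1/r)$. For a wave, the coefficients of $e^{i\xi x}$ in $v_1$, $v_2$ and $\curl v$ belong to $S_W(1)$, $S_W(r)$ and $S_W(1/r)$ respectively. It remains to multiply the weights in $\mathsf B(v,v')=(\curl v)(-v_2',v_1')$. Two waves of opposite frequencies contribute to $F^0$.
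\end{proof}

\subsection{Principal part of the linearized operator}
Let $U$ be a profile. Let $b$ be a real divergence-free field, vanishing on the wall, such that:
\begin{subequations}\label{hyp_b}
\begin{align}
\label{hyp_b1}b&\in S^\circ(h\ell),\\
\label{hyp_b2}b_1-U(y)&\in S^\circ\big(h\la t\ra\la y\ra\big)\quad\text{on }\{x\in W,\ y\leqslant2\ell\}.
\end{align}
\end{subequations}
The field $b$ is not required to solve any equation. The linearized operator is:
$$\mathsf Lv=\partial_tv+\mathsf B(b,v)+\mathsf B(v,b)-\theta^2\nabla^\perp\curl v.$$
Define $\mathsf Dg=\theta^2\rho_0^{-1}\zeta(y)\partial_y^2g$ in the collars and $\mathsf Dg=0$ elsewhere. For $\xi\neq0$, set:
\begin{align*}
\mathsf E\varphi&=\big(-\partial_t\partial_y\varphi+i\xi U'\varphi,\ \ i\xi\partial_t\varphi+U'\partial_y\varphi+U(\partial_y^2-\xi^2)\varphi\big),\\
\mathsf R\varphi&=(\partial_t+i\xi U)(\partial_y^2-\xi^2)\varphi-i\xi U''\varphi.
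\end{align*}
A direct computation gives:
\begin{equation}\label{curlE}
i\xi(\mathsf E\varphi)_2-\partial_y(\mathsf E\varphi)_1=\mathsf R\varphi.
\end{equation}

\begin{lemma}\label{LEM:principal}
The following assertions hold:
\begin{enumerate}
\item If $v$ is a slow field, then $\mathsf Lv\equiv\partial_tv-(\mathsf Dv_1,0)$.
\item If $v=\nabla^\perp(e^{i\xi x}\varphi)$ is a wave, then $\mathsf Lv\equiv e^{i\xi x}\mathsf E\varphi-(\mathsf Dv_1,0)$.
\item If $\xi\neq0$, $K\in S_W(1)\times S_W(1/r)$ and $i\xi K_2-\partial_yK_1\in hS_W(1/r)$, then $e^{i\xi x}K\equiv0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The viscous term is $\theta^2(\partial_y\omega,-\partial_x\omega)$ with $\omega=\curl v$. Its second component has weight $\theta^2/r$. In the collars, the first one equals:
$$-\theta^2\rho^{-1}\partial_y^2v_1-\theta^2\rho^{-1}\partial_x^2v_1+\theta^2(\partial_y\rho^{-1})\rho\,\omega.$$
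The last two terms have weights $\theta^2$ and $\theta^2\delta/r\leqslant\theta$. Where $y\geqslant1$, and outside the collars, the whole viscous term has weight $\theta^2$. Where $y\leqslant2$, replacing $\rho$ by $\rho_0$ makes an error of weight $\delta\theta^2/r\leqslant\theta$. Since $\theta\leqslant h$, the viscous term is $\equiv-(\mathsf Dv_1,0)$ in both cases.

By \eqref{hyp_b1}, the field $b/(h\ell)$ obeys the bounds of a slow field, without the factor $e^{\sigma t}$. The proof of Lemma~\ref{LEM:bilinear} shows that $\mathsf B(b,v)+\mathsf B(v,b)\in h\mathbf R$ when $v$ is slow. This proves the first assertion.

On the set $\{x\in W,\ y\leqslant2\ell\}$, \eqref{parameters} and \eqref{hyp_b} give:
$$\rho-1\in S^\circ(h),\qquad b_2\in S^\circ(hr),\qquad\curl b+U'\in S^\circ\big(h\la t\ra\la y\ra/r\big).$$
For a wave, we can therefore replace $b$, $\curl b$ and $\rho$ by $(U,0)$, $-U'$ and $1$, with an error in $h\mathbf R$. Each $x$-derivative falling on $\varphi$ gains a factor $\ell^{-1}\leqslant h$. The remaining terms are $e^{i\xi x}\mathsf E\varphi$, which proves the second assertion. The third one follows from the identity:
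$$i\xi e^{i\xi x}K-\nabla(e^{i\xi x}K_1)=e^{i\xi x}\big(-\partial_xK_1,\ i\xi K_2-\partial_yK_1\big).\qedhere$$
\end{proof}

\subsection{An approximate inverse}
The next lemma restores the no-slip condition. In its statement, $\xi=0$ if $v$ is a slow field.

\begin{lemma}\label{LEM:wall}
Let $v$ be a slow field or a wave, and write $v_1=e^{i\xi x}g$ in the collars. There exists a function $V$ on $\{y\leqslant2\}$, supported in $\{x\in W\}$ in the case of a wave, such that:
\begin{equation}\label{cond_V}
V\in S(\theta^2/r^2),\qquad V|_{y=0}=-g|_{y=0},\qquad\partial_tV-\mathsf D(V+g)\in hS(1).
\end{equation}
For any such $V$, the field $\hat v=\nabla^\perp(e^{i\xi x}\hat\varphi)$, where $\hat\varphi=-\zeta(y)\int_0^yV$, is of the same kind as $v$. Moreover $v+\hat v=0$ on the wall and $\mathsf L\hat v\equiv(\mathsf Dv_1,0)$.
\end{lemma}
\begin{proof}
In the variable $Y=\sqrt{\rho_0}\,y/\theta$, the source $\mathsf Dg\in S(\theta^2/r^2)$ satisfies the assumptions of Lemma~\ref{LEM:heat}, with $x$ as a parameter. The dependence of $\rho_0$ on $x$ only brings in the harmless operator $\delta Y\partial_Y$. We obtain a solution to $\partial_tV-\theta^2\rho_0^{-1}\partial_y^2V=\mathsf Dg$ with the prescribed boundary value, and it satisfies \eqref{cond_V}.

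Let now $V$ satisfy \eqref{cond_V}. Since $\int_0^2\theta^2r^{-2}\dd y\leqslant\theta$, we have $\hat\varphi\in S(\theta)\subset S(r)$. Moreover $-\partial_y\hat\varphi=V$ for $y\leqslant1$, while $\hat\varphi$ and all its derivatives are $\lesssim\theta e^{\sigma t}$ for $y\geqslant1$. Hence $\hat v$ is of the announced kind, cancels $v$ on the wall, and satisfies:
$$\partial_t\hat v_1-\mathsf D\hat v_1-\mathsf Dv_1\in he^{i\xi x}S(1).$$
The other terms given by Lemma~\ref{LEM:principal} are small. In the first component, $U'\hat\varphi$ has weight $\theta$. In the second one, all the terms have weight $\theta/r$, because $U\in S^\circ(r)$ on $\{y\leqslant2\}$.
\end{proof}

\begin{prop}\label{PROP:inverse}
For every real $F\in\mathbf R$, there exists a real $v\in\mathbf V$, vanishing on the wall, such that $\mathsf Lv+F\equiv0$.
\end{prop}
\begin{proof}
We treat each term of $F$ separately and take real parts at the end. For $F^0$, let $\Pi$ be the Leray projector and set $v=-\int_{-\infty}^t\Pi F^0$. By Lemma~\ref{LEM:leray}, $v$ is a slow field, and $\partial_tv+F^0$ is a gradient. For $e^{i\xi x}F^\xi$, Lemma~\ref{LEM:rayleigh} provides a wave $v=\nabla^\perp(e^{i\xi x}\varphi)$ such that:
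$$\mathsf R\varphi+i\xi F_2^\xi-\partial_yF_1^\xi\in hS_W(1/r).$$
By \eqref{curlE}, the third assertion of Lemma~\ref{LEM:principal} applies to $K=\mathsf E\varphi+F^\xi$. In both cases, the sum of $\mathsf Lv$ and of the term under consideration is $\equiv-(\mathsf Dv_1,0)$. We conclude by adding the field $\hat v$ of Lemma~\ref{LEM:wall}.
\end{proof}

\section{Creation of a sublayer}\label{SEC:sublayer}
We return to the physical variables, the time still ranging over $(-\infty,0]$.

\begin{definition}\label{DEF:layer}
Let $U$ be a profile. Let $\delta\geqslant\nu$, $a\leqslant1$ and $L\leqslant1$ be powers of $\nu$ such that $\delta\leqslant ah^2L$, and set $\tau=\delta/a$. Let $X\subset\{|x|\leqslant\cc h\}$ be a nonempty finite set of abscissas in the collar of $O$, at mutual distances at least $L/\cc$. A smooth real divergence-free field $b$, vanishing on $\Sigma$, is said to carry the layer $(U,\delta,a,L,X)$ if, for all $\alpha$:
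\begin{subequations}
\begin{equation}\label{layer1}
|\partial^\alpha b|\lesssim L^{-\alpha_0-\alpha_1}\min\{y+\delta,L\}^{-\alpha_2}
\end{equation}
everywhere, the minimum being read as $L$ outside the collars, and
\begin{equation}\label{layer2}
\big|\partial^\alpha\big(b_1-aU(y/\delta)\big)\big|\lesssim ah\,\la t/\tau\ra\la y/\delta\ra\,\tau^{-\alpha_0}(hL)^{-\alpha_1}(y+\delta)^{-\alpha_2}
\end{equation}
\end{subequations}
on the windows $\{{\rm dist}(x,X)\leqslant hL,\ y\leqslant2hL\}$.
\end{definition}

\begin{prop}\label{PROP:step}
Let $b$ carry the layer $(U,\delta,a,L,X)$. Assume either that $U$ is unstable, or that $b=0$ and $U=0$. Let $\eta\leqslant h$ be a power of $\nu$, and assume that:
\begin{equation}\label{cond_theta}
\theta:=\sqrt{\nu/(a\delta)}\leqslant a\eta h^2.
\end{equation}
Then, for every integer $N$, there exists a field $w$ with the following properties:
\begin{enumerate}
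\item $b+w$ carries a layer $(U^+,\theta\delta,a\eta,\delta,X^+)$, where $U^+$ is unstable, $(U^+)'(0)\neq0$ and $\delta\,\#X^+\geqslant hL\,\#X/\cc$.
\item For some $\sigma>0$ and all $\alpha$, $|\partial^\alpha w|\lesssim a\eta\,(\theta\delta)^{-|\alpha|}e^{\sigma t/\tau}$.
\item $\mathsf N(b+w)-\mathsf N(b)=G+g+\nabla q$, with $\|g\|_{\mathcal C^N}\leqslant\nu^N$. Here $G=0$ if $U$ is unstable, and $|\partial^\alpha G|\lesssim a\eta\,\tau^{-1-\alpha_0}\delta^{-\alpha_1-\alpha_2}$ if $U=0$.
\end{enumerate}
\end{prop}

\begin{proof}
The proof is divided into four steps.

\medskip\noindent{\bf First step: rescaling.}
Take $\delta$, $\tau$ and $a$ as units of length, time and velocity. The viscosity becomes $\theta^2$. Set:
$$\ell=hL/\delta,\qquad W=\bigcup_{\bar x\in X/\delta}[\bar x-\ell,\bar x+\ell],\qquad\chi(x)=\sum_{\bar x\in X/\delta}\zeta\big(2|x-\bar x|/\ell\big).$$
The intervals are disjoint and \eqref{parameters} holds. The inequality $\delta\leqslant ah^2L$ means that $1/a\leqslant h\ell$, and it implies that $\tau\leqslant L$. So \eqref{layer1} yields \eqref{hyp_b1}, and \eqref{layer2} yields \eqref{hyp_b2}. The results of Section~\ref{SEC:linear} apply.

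\medskip\noindent{\bf Second step: the leading term.}
If $U$ is unstable, Lemmas~\ref{LEM:many} and \ref{LEM:reproduce} provide modes $(\xi_j,\lambda_j,\varphi_j)$ with rational $\xi_j$, and coefficients $\gamma_j$, such that the profile \eqref{def_Uplus} is unstable and $(U^+)'(0)\neq0$. If $U=0$, we apply Lemma~\ref{LEM:reproduce} with $\Lambda=(0,\infty)$ and take $\xi_j=1$ and $\varphi_j=-ye^{-y}$. None of these objects depends on $\nu$. Define $v^0=I+\hat I$, where:
\begin{align*}
I&=\nabla^\perp\Big(\chi(x)\zeta(y/\ell)\,\Re\sum_j\gamma_je^{i\xi_jx+\lambda_jt}\varphi_j(y)\Big),\\
\hat I&=\nabla^\perp\Big(\chi(x)\zeta(y)\,\Re\sum_j\gamma_je^{i\xi_jx+\lambda_jt}\int_0^ye^{-\sqrt{\lambda_j}\,s/\theta}\dd s\Big).
\end{align*}
The field $\hat I$ is a sum of correctors as in Lemma~\ref{LEM:wall}, with $V=-\chi\gamma_je^{\lambda_jt-\sqrt{\lambda_j}y/\theta}$. Indeed, \eqref{cond_V} holds because $\varphi_j'(0)=-1$, the $y$-derivatives of $\varphi_j$ are bounded, and $\rho_0-1\in S^\circ(h)$ on $W$. Hence $v^0\in\mathbf V$ vanishes on the wall.

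For a mode we have $\mathsf R(e^{\lambda_jt}\varphi_j)=0$, and the cut-off $\zeta(y/\ell)$ makes an error in $hS_W(1/r)$. Lemma~\ref{LEM:principal} then gives $\mathsf Lv^0\equiv G^0$, where $G^0=0$ if $U$ is unstable and $G^0=\partial_tI$ if $U=0$.

\medskip\noindent{\bf Third step: the corrections.}
We construct real fields $w^k\in\eta v^0+\eta h\mathbf V$, vanishing on the wall, such that:
\begin{equation}\label{iteration}
\mathsf Lw^k+\mathsf B(w^k,w^k)=\eta G^0+\eta h^kF^k+\nabla q^k,\qquad F^k\in\mathbf R.
\end{equation}
Since $\eta\leqslant h$, Lemma~\ref{LEM:bilinear} allows us to take $w^1=\eta v^0$. Given $w^k$, Proposition~\ref{PROP:inverse} provides $v^k$ with $\mathsf Lv^k+F^k\equiv0$, and we set $w^{k+1}=w^k+\eta h^kv^k$. The new quadratic terms belong to $\eta^2h^k\mathbf R\subset\eta h^{k+1}\mathbf R$, so \eqref{iteration} holds at rank $k+1$.

The left hand side of \eqref{iteration} is $\mathsf N(b+w^k)-\mathsf N(b)$ in the rescaled variables. In the physical variables, $\eta h^kF^k$ becomes a force whose $\mathcal C^N$ norm is $\lesssim h^k\nu^{-2N-3}$. We fix $k$ so large that this norm is at most $\nu^N$, and we let $w$ be $w^k$ in physical variables. The second and third assertions follow.

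\medskip\noindent{\bf Fourth step: the new layer.}
Set $\delta^+=\theta\delta$, $a^+=a\eta$, $L^+=\delta$ and $\tau^+=\delta^+/a^+$. We have $\delta^+=\sqrt{\nu\delta/a}\geqslant\nu$, and \eqref{cond_theta} gives:
\begin{equation}\label{new_scales}
\delta^+\leqslant a^+h^2L^+,\qquad\tau^+\leqslant h^2\delta\leqslant h^2\tau.
\end{equation}
Let $P_0>0$ be a common period of the functions $e^{i\xi_jx}$. Let $X^+$ be the set of the points of $\delta P_0\mathbb Z$ lying within $hL/4$ of $X$. It has the announced cardinality. The bound \eqref{layer1} for the new parameters is satisfied by $b$, because the new scales are smaller. It is satisfied by $w$, because $w^k\in\mathbf V$ and $\tau\geqslant\delta$.

It remains to check \eqref{layer2} on the new windows, where $y\leqslant2h\delta$. We split $b+w$ into three parts.

Since $b_1$ vanishes on the wall, \eqref{layer1} gives:
$$|\partial^\alpha b_1|\lesssim\frac{y+\delta^+}{\delta}\,L^{-\alpha_0-\alpha_1}(y+\delta^+)^{-\alpha_2}.$$
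This is admissible, because $(y+\delta^+)/\delta=\theta\la y/\delta^+\ra$ with $\theta\leqslant a^+h$, and $L\geqslant\max\{\tau^+,h\delta\}$.

The part of $w$ coming from $\eta h\mathbf V$ has derivatives $\lesssim a^+h\,\tau^{-\alpha_0}\delta^{-\alpha_1}(y+\delta^+)^{-\alpha_2}$, which is admissible as well.

The leading part is $a^+v^0$. We compute in the rescaled variables, measuring $x$ from a point of $X^+/\delta$. Then $|x|\leqslant h$, $y\leqslant2h$, all the cut-off functions are equal to $1$, and:
\begin{multline*}
v_1^0-U^+(y/\theta)=\Re\sum_j\gamma_j\Big[\big(e^{i\xi_jx+\lambda_jt}-1\big)\big(1-e^{-\sqrt{\lambda_j}\,y/\theta}\big)\\
-e^{i\xi_jx+\lambda_jt}\big(1+\varphi_j'(y)\big)\Big].
\end{multline*}
This function is $O(h+|t|)$, and it remains so after any number of applications of $(\tau^+/\tau)\partial_t$, $h\partial_x$ and $(y+\theta)\partial_y$. By \eqref{new_scales}, the rescaled time $|t|$ is at most $h$ times the physical time measured in units of $\tau^+$. This proves \eqref{layer2} and completes the proof.
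\end{proof}

\section{The cascade}\label{SEC:cascade}
\subsection{Iteration}
\begin{lemma}\label{LEM:cascade}
Let $\varepsilon>0$ and $K\geqslant0$. If $\kappa$ is small enough, depending only on $\varepsilon$ and $K$, the following holds. Let $b$ carry a layer $(U_1,\delta_1,a_1,L_1,X_1)$, with $U_1$ unstable, $a_1\geqslant h^K$, $L_1\geqslant h^K$ and $h^K\sqrt\nu\leqslant\delta_1\leqslant\sqrt\nu$. Set $\tau_1=\delta_1/a_1$. Then, for every $N$, there exist $\sigma>0$ and a smooth divergence-free field $w$, vanishing on $\Sigma$, such that:
\begin{equation}\label{bound_w}
|\partial^\alpha w|\lesssim h\,\nu^{-|\alpha|}e^{\sigma t/\tau_1},\qquad\mathsf N(b+w)-\mathsf N(b)=g+\nabla q,\quad\|g\|_{\mathcal C^N}\leqslant\nu^N,
\end{equation}
and $\curl(b+w)$ is $\varepsilon$-extremal at time $t=0$.
\end{lemma}
\begin{proof}
Fix $n\geqslant2$ such that $2^{-n}\leqslant\varepsilon/10$. We apply Proposition~\ref{PROP:step} $n-1$ times, with $\eta=h$ and with $N+1$ in place of $N$. The parameters obey $a_{j+1}=ha_j$ and $\delta_{j+1}=\sqrt{\nu\delta_j/a_j}$. Hence, for $j\leqslant n$:
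$$a_j=\nu^{O(\kappa)},\qquad\delta_j=\nu^{1-2^{-j}+O(\kappa)},\qquad\theta_j=\nu^{2^{-j-1}+O(\kappa)},$$
the implied constants depending only on $n$ and $K$. For $\kappa$ small, \eqref{cond_theta} is thus satisfied at each step. Let $w$ be the sum of the $n-1$ perturbations. The time scales decrease by \eqref{new_scales}, so \eqref{bound_w} holds.

The field $u=b+w$ carries a layer $(U,\delta,a,L,X)$ with $\delta=\delta_n$, $a=a_n$ and $U'(0)\neq0$. The total length of its windows is $2hL\,\#X\geqslant h^{K+n}/\cc$. By \eqref{layer1} and incompressibility, $|\partial_xu_2|\lesssim L^{-1}\leqslant h^2a/\delta$ and $|\partial_y\partial_xu_2|\lesssim L^{-2}\leqslant h^4a/\delta^2$. In the windows $\rho=1+O(h)$. So \eqref{layer2} gives, for $\omega=\curl u$ at $t=0$:
$$\omega=-\frac a\delta\big(U'(y/\delta)+o(1)\big),\qquad\partial_y\omega=-\frac a{\delta^2}\big(U''(y/\delta)+o(1)\big),$$
uniformly in the windows when $y/\delta$ remains bounded. The function $U''$ is not identically zero, because $U'$ decays and $U'(0)\neq0$. Therefore $|\omega|\geqslant a/(\cc\delta)$ on the wall in the windows, and:
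$$\|\omega\|_{L^p}\geqslant\frac a{\cc\,\delta}\big(h^{K+n}\delta\big)^{1/p},\qquad\|\nabla\omega\|_{L^2}^2\geqslant\frac{a^2h^{K+n}}{\cc\,\delta^3},$$
with $\cc$ independent of $p$. The conclusion follows when $\kappa$ is small enough.
\end{proof}

To obtain fields that vanish at the initial time we use a cut-off. Let $w$ satisfy $\mathsf N(b+w)-\mathsf N(b)=g+\nabla q$, and let $z(t)=\zeta(-2t/T)$ for some $T>0$. Then:
\begin{equation}\label{cutoff}
\mathsf N(b+zw)-\mathsf N(b)=zg+z'w+(z^2-z)\mathsf B(w,w)+\nabla(zq).
\end{equation}
Assume that each derivative of $w$ is bounded by a power of $\nu$ times $e^{\sigma t/\tau}$, where $\tau$ is a positive power of $\nu$, and take $T=\sqrt\tau$. The second and third terms in the right hand side are supported in $\{-T\leqslant t\leqslant-T/2\}$. They are smaller than any power of $\nu$, together with all their derivatives.

\subsection{Proofs of the theorems}
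\begin{proof}[Proof of Theorem~\ref{THEO:prandtl}]
Let $b(t)=\zeta(-2t/t_\ast)\,u_\nu(t_\ast+t)$, extended by $0$ for $t\leqslant-t_\ast$. For $\kappa\leqslant1/4$, this field carries the layer $(U,\sqrt\nu,1,1,\{0\})$. Indeed, \eqref{layer1} follows from the first bound in \eqref{hyp_prandtl}. This bound also controls $b_1(t,x,y)-b_1(0,0,y)$ by $|t|+|x|$, and together with the second bound it yields \eqref{layer2}.

Apply Lemma~\ref{LEM:cascade} with $K=0$ and with $2N+1$ in place of $N$, and use \eqref{cutoff} with $T=\nu^{1/4}$. The field $\tilde u_\nu(t)=u_\nu(t)+(zw)(t-t_\ast)$ solves \eqref{NS} with a force $f_\nu+g_\nu$, where $\|g_\nu\|_{\mathcal C^N}\leqslant\nu^N$. It has the same initial value as $u_\nu$, and $|\tilde u_\nu-u_\nu|\lesssim h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THEO:rest}]
Fix an integer $m\geqslant1$. Let $\kappa$ be given by Lemma~\ref{LEM:cascade} for $\varepsilon=1/m$ and $K=2m+4$, and assume in addition that $(2m+7)\kappa\leqslant1/2$. The field $b=0$ carries the layer $(0,h^2,1,1,\{0\})$. Apply Proposition~\ref{PROP:step} with $\eta=h^{2m+4}$ and $N=2m$. Condition \eqref{cond_theta} holds, since $\theta=\sqrt\nu/h$. We obtain a field carrying an unstable layer with $\delta_1=h\sqrt\nu$, $a_1=h^{2m+4}$ and $L_1=h^2$. We then apply Lemma~\ref{LEM:cascade} to this field, again with $N=2m$.

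Let $w$ be the resulting total field. It decays exponentially in the past on the time scale $h^2$, and $|w|\lesssim h$. Use \eqref{cutoff} with $b=0$ and $T=h$, and translate the time by $t_\nu=h$. We get a solution to \eqref{NS} on $[0,t_\nu]$, which starts from rest and whose vorticity at time $t_\nu$ is $(1/m)$-extremal. Its force is flat at $t=0$, and the $\mathcal C^m$ norm of this force is:
$$\lesssim\eta\,h^{-2-2m}+\nu^{2m}h^{-m}\leqslant2h^2.$$
We extend the force beyond $t_\nu$ with Seeley's operator \cite{See}, which is bounded in $\mathcal C^m$ uniformly in $t_\nu$.

Thus, for each $m$ and all $\nu$ below some threshold, there is a force in $\mathfrak X$ for which the vorticity at time $t_\nu$ is $(1/m)$-extremal, while $t_\nu$, the $\mathcal C^m$ norm of the force and $\sup_{[0,t_\nu]\times\F}|u_\nu|$ are at most $1/m$. It suffices to let $m$ tend to infinity slowly enough as $\nu\to0$.
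\end{proof}

\begin{proof}[Proof of Theorem~\ref{THEO:generic}]
Let $\mathcal O_m$ be the set of the forces $f\in\mathfrak X$ such that \eqref{generic} holds for some $\nu_m$ and $t_m$ in $(0,1/m)$. The three norms in \eqref{generic} are lower semicontinuous with respect to the $L^2$ convergence of the velocity, so $\mathcal O_m$ is open.

The forces vanishing near $t=0$ are dense in $\mathfrak X$. Let $f$ be such a force and let $f_\nu$ be given by Theorem~\ref{THEO:rest}. For $\nu$ small, $f+f_\nu=f_\nu$ on $[0,t_\nu]$. By uniqueness, the corresponding solutions coincide on this interval, and so $f+f_\nu\in\mathcal O_m$. Since $f_\nu\to0$, the set $\mathcal O_m$ is dense. We conclude with Baire's theorem.
\end{proof}

\subsection{Optimality of the exponent}
The following bound is a standard consequence of the smoothing properties of the Stokes semigroup.
\begin{prop}\label{PROP:upper}
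Let $\nu\leqslant1$ and let $u$ be a smooth solution to \eqref{NS} starting from rest. If $|u|\leqslant1$ and $|f|\leqslant1$ on $[0,t_1]\times\F$, then $|\nabla u|\lesssim\nu^{-1}$ on this set.
\end{prop}
\begin{proof}
Fix $p\in(2,\infty)$. The Stokes semigroup is analytic in $L^p$, and its generator has its domain in $W^{2,p}$; see \cite{Giga}. By interpolation, its gradient at time $s\leqslant1$ has norm at most $\cc s^{-1/2}$ from $L^p$ to $L^p$, and at most $\cc s^{-1/2-1/p}$ from $L^p$ to $L^\infty$. Extend $u$ and $f$ by zero for $t<0$, and let $M=\sup_{t\leqslant t_1}\|\nabla u(t)\|_{L^p}$. For $0<\beta\leqslant1$, Duhamel's formula on $[t-\beta\nu,t]$ gives:
$$M\leqslant\cc\beta^{-1/2}\nu^{-1}+\cc\beta^{1/2}(M+1).$$
Choosing $\beta$ small, we get $M\leqslant\cc\nu^{-1}$. The same formula then yields $\|\nabla u\|_{L^\infty}\leqslant\cc\nu^{-1-2/p}$, and $p$ is arbitrarily large.
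\end{proof}

\section{Concluding remarks}\label{SEC:conclude}
In the solutions constructed above, the wall shear stress $\nu|\omega|$ and the rate of dissipation $\nu\|\omega\|_{L^2}^2$ reach the size $\nu^{o(1)}$, where Prandtl's theory predicts $\nu^{1/2}$. By Theorem~\ref{THEO:prandtl}, this can happen while the velocity remains uniformly close to a Prandtl expansion. Since the vorticity stays bounded in the absence of walls, the effect is entirely due to the no-slip condition.

Three questions are not answered here. The first is whether the same growth occurs without any force. The second is whether the loss $\nu^{o(1)}$ can be removed, which would require following each instability up to an amplitude of order one. The third concerns the duration of the phenomenon. Our last layer lives for a time $\nu^{1-o(1)}$ only, whereas a failure of Kato's criterion requires a dissipation that does not vanish after integration in time.

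\appendix
\section{Three linear problems}\label{APP}
We use the rescaled variables and the notation of Section~\ref{SEC:linear}.

\subsection{The Leray projector}
\begin{lemma}\label{LEM:leray}
If $F\in S(1)\times S(\ell/r)$, then $\Pi F$ is a slow field.
\end{lemma}
\begin{proof}
In each collar, set $q=\int_y^\infty\zeta(s/\ell)F_2\dd s$. The integral of $1/r$ over $(0,2\ell)$ is logarithmic in $\nu$, so $q\in S(\ell)$. Both components of $F+\nabla q$ belong to $S(1)$, and we may assume that this is true of $F$.

Let $v=\Pi F$ and $2<p<\infty$. The projector is bounded in $L^p$ \cite{FM}, with a norm invariant under dilations. Hence $\|v(t)\|_{L^p}\lesssim\delta^{-2/p}e^{\sigma t}$. Since $\delta\geqslant\nu$ and $p$ is arbitrary, the factor $\delta^{-2/p}$ will be absorbed in the symbol $\lesssim$. At distance at least $\ell$ from the wall, the required bounds follow from interior estimates for the system $\nabla\cdot v=0$, $\curl v=\curl F$, on balls of radius $\ell/2$.

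In a box of size $3\ell$ resting on the wall, write $v=\nabla^\perp\psi$ with $\psi=0$ on $\{y=0\}$. Then $(\partial_x^2+\partial_y^2)\psi=\partial_xF_2-\partial_yF_1$. Rescale the box to unit size, and apply the local $W^{1,p}$ estimate for the Dirichlet problem successively to $\psi,\partial_x\psi,\partial_x^2\psi,\ldots$ This bounds every $(\ell\partial_x)^kv$ in $L^p$ on a smaller box. The identities
$$\partial_yv_2=-\partial_xv_1,\qquad\partial_y(v_1-F_1)=\partial_x(v_2-F_2)$$
then bound $(\ell\partial_x)^kv_2$ and $(\ell\partial_x)^k(v_1-F_1)$ in $W^{1,p}$, and hence in $L^\infty$. The same identities give the bounds on the $y$-derivatives by induction, since $r\leqslant\ell$. Finally, $\partial_t$ commutes with $\Pi$.
\end{proof}

\subsection{Rayleigh's equation}
\begin{lemma}\label{LEM:rayleigh}
Let $\xi\neq0$ and $H\in S_W(1/r)$. There exists $\varphi\in S_W(r)$, vanishing on the wall, such that $\mathsf R\varphi-H\in hS_W(1/r)$.
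\end{lemma}
\begin{proof}
We solve $\mathsf R\varphi=H$ exactly on the half-line $y\geqslant0$. The variable $x$ is a parameter and the construction is linear, so that $x$-derivatives and supports in $x$ need no further attention.

Let $\mathsf G$ be the inverse of $\partial_y^2-\xi^2$ with a Dirichlet condition at $y=0$. Its kernel and the $y$-derivative of its kernel are bounded by $\cc e^{-|\xi||y-s|}$. Therefore:
\begin{equation}\label{green}
|\Omega|\lesssim r^{-1}\la y\ra^{-M}\quad\Longrightarrow\quad|\mathsf G\Omega|\lesssim r\la y\ra^{-M}\ \text{ and }\ |\mathsf G\Omega|+|\partial_y\mathsf G\Omega|\lesssim\la y\ra^{-M}.
\end{equation}
Define also:
$$\mathsf TH(t)=\int_{-\infty}^te^{-i\xi U(y)(t-s)}H(s)\dd s.$$
This operator preserves the bounds defining $S(m)$, at each order of differentiation. Indeed, derivatives of the exponential produce powers of $t-s$, which are integrable against $e^{\sigma s}$.

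On the Banach space of bounded continuous functions on $[0,\infty)$, consider the bounded operator $\mathsf A=-i\xi U+i\xi U''\mathsf G$, which is independent of $\nu$. The first term has purely imaginary spectrum and the second one is compact. By the analytic Fredholm theorem, the spectrum of $\mathsf A$ in $\{\Re z>0\}$ is discrete. Lowering $\sigma$ if necessary, we may assume that it does not meet the line $\{\Re z=\sigma\}$. Let $\Pi_-$ and $\Pi_+$ be the Riesz projectors associated with the parts of the spectrum on the left and on the right of this line. With $H^1=i\xi U''\mathsf G\mathsf TH$, set:
$$\Omega^1(t)=\int_{-\infty}^te^{(t-s)\mathsf A}\Pi_-H^1(s)\dd s-\int_t^0e^{(t-s)\mathsf A}\Pi_+H^1(s)\dd s.$$
Then $\partial_t\Omega^1=\mathsf A\Omega^1+H^1$. By \eqref{green}, the function $\Omega^1$ and its time derivatives are $\lesssim e^{\sigma t}$.

Let $\Omega=\mathsf TH+\Omega^1$ and $\varphi=\mathsf G\Omega$. Then $\mathsf R\varphi=H$, and $\varphi$ and its time derivatives are $\lesssim e^{\sigma t}$. Since $\Omega$ tends to zero as $t\to-\infty$, we have:
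$$\Omega=\mathsf T\big(H+i\xi U''\varphi\big).$$
The rapid decay of $U''$ shows that $|\partial_t^k\Omega|\lesssim e^{\sigma t}r^{-1}\la y\ra^{-M}$ for all $k$ and $M$. Now \eqref{green} gives the required bounds on $\varphi$ and $\partial_y\varphi$. Those on higher derivatives follow by induction, from the last formula and from $\partial_y^2\varphi=\Omega+\xi^2\varphi$. Finally, we multiply $\varphi$ by $\zeta(y/\ell)$. The resulting error is supported where $\la y\ra^{-1}\leqslant\ell^{-1}\leqslant h$, and so it belongs to $hS_W(1/r)$.
\end{proof}

\subsection{The heat equation}
\begin{lemma}\label{LEM:heat}
Let $\sigma>0$, and let $H(t,Y)$ and $g(t)$ be smooth for $t\leqslant0$ and $Y\geqslant0$, with
$$|\partial_t^k\partial_Y^qH|\leqslant C_{k,q}e^{\sigma t}\la Y\ra^{-2-q},\qquad|\partial_t^kg|\leqslant C_{k,0}e^{\sigma t}.$$
The problem $\partial_tV-\partial_Y^2V=H$, $V(t,0)=g(t)$, has a solution that depends linearly on the data and obeys bounds of the same form as $H$. Each of its constants is controlled linearly by finitely many of the $C_{k,q}$.
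\end{lemma}
\begin{proof}
The solution is given by convolution in time with the heat and Poisson kernels of the half-line. All its time derivatives are $O(e^{\sigma t})$, uniformly in $Y$. The same is true of all its derivatives, by the equation and by interpolation in $Y$. If $B$ is large enough, depending on $\sigma$ and $q$, the function $\Phi=e^{\sigma t}(B+Y)^{-2-q}$ satisfies $(\partial_t-\partial_Y^2)\Phi\geqslant\sigma\Phi/2$. The maximum principle then bounds $|\partial_t^k\partial_Y^qV|$ by a multiple of $\Phi$.
\end{proof}

\end{document}
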